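# Percolation of Plaquettes in Hyperbolic Space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Bernoulli percolation of the $k$-cells of a periodic tiling of $\mathbb H^n$. For every $1\le k\le n-1$ we prove that there is a nonuniqueness phase: an interval of parameters in which infinitely many independent $(k-1)$-cycles bound an infinite open chain but no finite one, and the same holds for the dual process. For $k=1$ this is the phase with infinitely many infinite clusters. We also show that the free and wired minimal spanning acycles differ in each of these degrees, for all factor of i.i.d. weights. The main tool is a theorem on linear relations among a sparse random family of vectors over a hyperbolic group.

## 1. Introduction

This paper concerns percolation of cells of arbitrary dimension in hyperbolic space. Benjamini and Schramm [BS01] found a nonuniqueness phase for the edges of a tiling of $\mathbb H^2$. We show that it is present in every $\mathbb H^n$, for cells of every intermediate dimension.

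For background, see [LP16] on percolation and mass transport, [ACCFR83] and [DKS20] on plaquette percolation, and [BH99] on hyperbolic groups.

**Plaquette percolation.** Let $X$ be a **periodic tiling** of $\mathbb H^n$, that is, a face-to-face tiling by compact convex polytopes with a cocompact group of symmetries. Chains have coefficients in a fixed countable field $\mathbb F$. Let $\omega_p$ be the random set of **open** $k$-cells, each present independently with probability $p$.

Given a set $\omega$ of open cells, consider the boundaries of finite $k$-chains of $X$. Let $\mathcal F(\omega)$ consist of those that bound a finite open chain, and $\mathcal W(\omega)$ of those that bound a possibly infinite open chain. Set
$$N(\omega):=\dim\mathcal W(\omega)/\mathcal F(\omega).$$
Define $N^\dagger(\omega)$ in the same way from the $(n-k)$-cells dual to the closed cells. Equivalently, use coboundaries in place of boundaries and closed cells in place of open ones.

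If $k=1$ and there are $m\ge1$ infinite clusters, then $N=m-1$. Thus $N=0$ is the higher-dimensional form of uniqueness. This formulation appears in [KBS26, §9], and infinite chains are used in [DS24] to describe boundary conditions. Both $N$ and $N^\dagger$ vanish a.s. when $p$ is near $0$ or $1$ (Remark 3.4).

**Theorem 1.1.** *Let $X$ be a periodic tiling of $\mathbb H^n$, and let $1\le k\le n-1$. There is a nonempty open interval of $p$ for which a.s.*
$$N(\omega_p)=N^\dagger(\omega_p)=\infty .$$

The case $n=2$ is due to [BS01]. For $k=1$, nonuniqueness on hyperbolic graphs was proved by Hutchcroft [Hut19], and the conjecture of [BS96] for all nonamenable quasi-transitive graphs was recently proved in [OAI26]. Duality then gives nonuniqueness for $k=n-1$.

We know of no earlier result for $2\le k\le n-2$. There are then no clusters or two-point function to work with. Euler's formula, used in [BS01], has an $\ell^2$ analogue (compare [Gab05]), but the $\ell^2$-Betti numbers of $\mathbb H^n$ vanish outside degree $n/2$ [Dod79].

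**Minimal spanning acycles.** Give the $k$-cells distinct real weights. The **free minimal spanning acycle** is obtained by deleting each cell that is the heaviest in some finite cycle. For the **wired** one, infinite cycles are allowed too. For $k=1$ these are the minimal spanning forests, whose connection with nonuniqueness is due to Lyons, Peres and Schramm [LPS06]. For finite complexes see [STY17].

Throughout, $\Gamma$ is a non-elementary, residually finite hyperbolic group.

**Theorem 1.2.** *Let $\Gamma$ act cocompactly on a contractible regular cell complex $X$, permuting the cells freely. Let $k\ge1$, and suppose that $H_c^j(X;\mathbb F)=0$ for $j\le k$. Give the $k$-cells distinct weights that are a factor of i.i.d. Then the free and wired minimal spanning acycles differ a.s.*

The conclusion of Theorem 1.1 holds for all such $X$ and $k$. This includes periodic cell decompositions of the other rank one symmetric spaces of noncompact type.

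**Sparse linear algebra.** A **family** $S$ is a factor of i.i.d. process that places a finite list of members at each element of $\Gamma$. Its **density** $\|S\|$ is the expected length of a list, and is always assumed finite. Let $\mathbb F[S]$ be the space of finite linear combinations of members. A **map** between such spaces is a linear map that is a factor of i.i.d. No bound is imposed on its range of interaction.

A line in a subspace $M\subset\mathbb F[Z]$ is **isolated** if it consists of all the vectors of $M$ supported in some ball of $\Gamma$. To define the density of a set of lines, let each spread a unit of mass evenly over its support.

**Theorem 1.3.** *There are $\epsilon_*>0$ and $C_*<\infty$ such that the following hold for every map $U:\mathbb F[S]\to\mathbb F[Z]$ with $\|S\|\le\epsilon_*$.*

*(a) Every map $\mathbb F[Y]\to\ker U$ is a composition of maps $\mathbb F[Y]\to\mathbb F[S']\to\ker U$ with $\|S'\|\le C_*\|S\|$.*

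*(b) The isolated lines of the image of $U$ have density at most $C_*\|S\|$.*

In short, sparse generators have sparse relations. The model is Cohn's theorem that ideals in free group algebras are free [Coh64]. Avramidi and Delzant [AD23] extended it to ideals with few generators, for groups acting on hyperbolic spaces with large displacement, and deduced that certain complexes need many cells in every intermediate dimension. We borrow their idea of studying a cancellation through the overlaps of its outermost terms.

Here there is no displacement hypothesis, and generators may form arbitrarily large clumps. We control the clumps using a weighted form of Frączyk's theorem on sparse factors of i.i.d. [Fra25]. In place of a division algorithm we use a deformation argument.

Section 3 deduces Theorems 1.1 and 1.2 from Theorem 1.3, which is proved in Sections 4–6. The last section lists some open problems.

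## 2. Terminology and Preliminaries

Fix a Cayley graph of $\Gamma$, with metric $d$ and balls $B(x,r)$ of cardinality $|B_r|$. Write $(x|y)_o=\frac12\big(d(o,x)+d(o,y)-d(x,y)\big)$, and fix an integer $\delta\ge1$ such that
$$(x|z)_o\ge\min\{(x|y)_o,(y|z)_o\}-\delta. \tag{2.1}$$
Every geodesic from $x$ to $y$ then has a vertex within distance $(x|y)_o+2\delta+1$ of $o$. Set
$$\beta:=6\delta+2,\qquad\theta:=4\delta+1,\qquad q(s):=2^{-s/(2\delta)}.$$
We use the standard inequality
$$q\big((x_0|x_m)_o\big)\le2\sum_{i=1}^m q\big((x_{i-1}|x_i)_o\big). \tag{2.2}$$
It follows by induction: remove a term that leaves at most half the sum on either side, and apply (2.1) twice. The letter $C$ denotes constants that depend only on the Cayley graph.

A **factor** is a measurable equivariant function of atomless i.i.d. labels on $\Gamma$. We add further independent labels when convenient. The site of a member $a$ of a family is denoted by $c_a$.

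A choice among countably many possibilities at each site can be made as a factor, by taking the first possibility at the identity and translating. All choices below are made this way. In particular, a map with values in the image of another map lifts through it.

**Lemma 2.1.** *If maps $V:\mathbb F[A]\to\mathbb F[B]$ and $W:\mathbb F[B]\to\mathbb F[A]$ satisfy $WV=\mathrm{id}$, then $\|A\|\le\|B\|$.*

*Proof.* Keep only the first $R$ members at each site, and only matrix entries between sites at distance at most $R$. The members of $A$ for which $WVa=a$ still holds have density $\alpha_R$, and $\alpha_R\to\|A\|$.

Approximate the truncated data by functions of finitely many labels. Evaluate these on a finite quotient $Q$ of $\Gamma$ with large injectivity radius and i.i.d. labels. We obtain finite matrices whose product fixes, on average, at least $(\alpha_R-o(1))|Q|$ basis vectors. This product passes through a space of expected dimension at most $(\|B\|+o(1))|Q|$. Hence $\alpha_R\le\|B\|$. ∎

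A **mark** is a pair $y=(c,r)\in\Gamma\times\mathbb Z$, thought of as a ball whose radius may be negative. Its **height** from $o$ is $|y|_o:=d(o,c)+r$. Let $\mathcal B(o,D):=\{y:|y|_o\le D\}$.

A family is **marked** if each member $a$ has a radius $r_a\in\mathbb Z$, chosen as a factor and bounded below by a constant. We identify $a$ with $(c_a,r_a)$ when computing heights. For a vector $v$, let $|v|_o$ be the largest height in its support, with $|0|_o=-\infty$. The **radius** of $v\ne0$ is $\operatorname{rad}v:=\min_o|v|_o$, and any minimizer is a **center**.

A **lens** at $(u,\rho)$ is a set of the form
$$\Lambda=\mathcal B(u,\rho)\cap\mathcal B(o,H),\qquad H\ge d(o,u)+\rho-\beta.$$
Note that $\mathcal B(u,\rho-\beta)\subset\Lambda\subset\mathcal B(u,\rho)$. Part (b) below is a version of the finiteness of cone types [Can84].

**Lemma 2.2.** *(a) If $c$ is a center of $v$, then $|v|_o\le d(o,c)+\operatorname{rad}v\le|v|_o+\beta$ for every $o$.*

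*(b) There are at most $C$ lenses at each $(u,\rho)$.*

*Proof.* (a) The first inequality is the triangle inequality. Let $m=2\delta+1$. The second is clear if $d(o,c)\le m$. Otherwise, take $c'$ on a geodesic $[c,o]$ at distance $m$ from $c$, and take $z$ in the support of $v$ with $|z|_{c'}\ge\operatorname{rad}v\ge|z|_c$. Then $|z|_c\ge\operatorname{rad}v-m$ and $(c_z|c')_c\le m/2$. By (2.1), $(c_z|o)_c\le m/2+\delta$. Thus
$$|z|_o=|z|_c+d(o,c)-2(c_z|o)_c\ge\operatorname{rad}v+d(o,c)-\beta.$$

(b) We may assume that $H-d(o,u)\le\rho$. Since $|y|_o=|y|_u+d(o,u)-2(c|o)_u$ for $y=(c,r)$, the lens is determined by $H-d(o,u)$ and the function $c\mapsto\min\{2(c|o)_u,\beta\}$. Put
$$\phi(c):=d(u,c)+d(o,u)-\min\{d(o,z)+d(z,c):z\in B(u,\beta+2\delta+1)\}.$$
If $(c|o)_u\le\beta$, a geodesic $[o,c]$ meets this ball, so $\phi(c)=2(c|o)_u$. Otherwise, taking $z\in[u,c]$ at distance $\beta$ from $u$ gives $\phi(c)\ge2(z|o)_u\ge2(\beta-\delta)\ge\beta$. So the function above equals $\min\{\phi,\beta\}$. Finally, $\phi$ depends only on the restriction of $d(o,\cdot)-d(o,u)$ to the ball, for which there are boundedly many possibilities. ∎

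## 3. The Number of Fillings

In this section $X$ and $k$ are as in Theorem 1.2, and we assume Theorem 1.3. Orient the cells equivariantly and choose orbit representatives, so that the $j$-cells form a family. Let $C_j$ be the space of finite $j$-chains, which we also regard as finite cochains. Let $\partial^*$ be the transpose of $\partial$.

A system of linear equations, each in finitely many unknowns, is solvable unless a finite combination of them reads $0=1$. Hence, for $\sigma\notin\omega$:

(∗) *$\partial\sigma\notin\mathcal W(\omega)$ if and only if some $\partial^*f$, with $f\in C_{k-1}$, is nonzero on $\sigma$ and vanishes on $\omega$.*

In particular, $\sigma$ belongs to the wired acycle exactly when it is the lightest cell of some such $\partial^*f$.

Call degree $j$ **cheap** if for every $\epsilon>0$ there are a family $S$ with $\|S\|\le\epsilon$ and maps such that
$$\mathrm{id}=\partial g+h\partial+WV\quad\text{on }C_j,\qquad V:C_j\to\mathbb F[S]. \tag{3.1}$$
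The name follows the related notion in [ABFG25].

Replacing $\partial$ by $\partial^*$ gives an equivalent definition. Indeed, delete all matrix entries of $g,h,W,V$ between sites more than $R$ apart. The cells on which (3.1) then fails have density tending to $0$ as $R\to\infty$. Adding them to $S$ restores (3.1), now with maps of bounded range. Such maps can be transposed. The converse is proved in the same way.

**Lemma 3.1.** *If the free and wired minimal spanning acycles agree a.s., then degree $k$ is cheap.*

*Proof.* Divide $\mathbb R$ into finitely many intervals and fix $R$. Define two sets of cells.

- $P$ consists of the cells $\sigma$ for which some finite cycle $z_\sigma$ has coefficient $1$ at $\sigma$ and all its other cells in lower weight intervals.
- $Q$ consists of the cells $\tau$ for which some $\partial^*f_\tau$ has coefficient $1$ at $\tau$ and all its other cells in higher intervals, with $f_\tau$ supported within distance $R$ of $\tau$.

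Cycles are orthogonal to coboundaries, so $P\cap Q=\emptyset$. By hypothesis and (∗), the set $S$ of remaining cells has arbitrarily small density for suitable intervals and large $R$.

Subtract the witnesses from one another, one interval at a time. We may then assume that $z_\sigma$ contains no other cell of $P$, and that $\partial^*f_\tau$ contains no other cell of $Q$. The $f_\tau$ still have bounded range.

Since $X$ is contractible, the map $x\mapsto\sum_{\sigma\in P}x_\sigma z_\sigma$ has the form $\partial g$. Put $h(b):=\sum_{\tau\in Q}\langle f_\tau,b\rangle\tau$. The chain $x':=x-\partial gx$ is supported on $Q\cup S$, and
$$h\partial x=h\partial x'=x'|_Q+h\partial(x'|_S).$$
Thus (3.1) holds with $Vx=x'|_S$ and $W=\mathrm{id}-h\partial$. ∎

**Lemma 3.2.** *If $2\le j\le k$ and degree $j$ is cheap, then so is degree $j-1$.*

*Proof.* Write $\mathrm{id}=\partial^*g+h\partial^*+WV$ on $C_j$, with $\|S\|$ small. On $C_{j-1}$ this gives
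$$\partial^*=\partial^*g\partial^*+WV\partial^*.$$
Applying $\partial^*$ shows that $V\partial^*$ takes values in the kernel of $U:=\partial^*W$. By Theorem 1.3(a), $V\partial^*=W'V'$ with $W':\mathbb F[S']\to\ker U$ and $\|S'\|\le C_*\|S\|$.

The values of $WW'$ are cocycles and $H_c^j=0$, so $WW'=\partial^*W''$. Hence $\mathrm{id}-g\partial^*-W''V'$ takes values in the cocycles of degree $j-1$. Since $H_c^{j-1}=0$, it equals $\partial^*g'$ for some map $g'$. ∎

**Lemma 3.3.** *Degree $1$ is not cheap.*

*Proof.* Suppose that it is. Identify $\Gamma$ with an orbit of vertices of $X$. Let $D$ be large, and let $Z\subset\Gamma$ be a Bernoulli set of density $p=1/|B_D|$. Let $M\subset\mathbb F[Z]$ consist of the vectors whose coefficients sum to zero. Choose a map $\varphi:C_0\to\mathbb F[Z]$ that sends each vertex to a point of $Z$ and fixes $Z$.

Take (3.1) with $\|S\|\le p$. Each $b\in M$ equals $\partial x$ for some $x\in C_1$, so
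$$b=\varphi b=\varphi\partial hb+\varphi\partial WVx.$$
Thus $M$ is spanned by the vectors $\varphi\partial hz$, $z\in Z$, and $\varphi\partial Ws$, $s\in S$, all of which lie in $M$. By Theorem 1.3(b), its isolated lines have density at most $2C_*p$.

Now condition on two points at distance $2D$ belonging to $Z$. With probability at least $1/4$, the ball of radius $D$ about a fixed midpoint contains no other point of $Z$. Their difference then spans an isolated line. If $s_m$ is the size of a sphere of radius $m$, we get $p^2s_{2D}/8\le2C_*p$, or
$$s_{2D}\le16C_*|B_D|.$$
But $s_m$ is submultiplicative, with growth rate $\lambda>1$. So $s_{2D}\ge\lambda^{2D}$ while $|B_D|=\lambda^{D+o(D)}$, a contradiction. ∎

*Proof of Theorem 1.2.* By the three lemmas, the acycles differ with positive probability. By ergodicity, they differ a.s. ∎

*Proof of Theorem 1.1.* By the theorems of Malcev and Selberg, the symmetry group of $X$ has a residually finite, torsion-free subgroup $\Gamma$ of finite index. Also $H_c^j(\mathbb H^n;\mathbb F)=0$ for $j<n$. So Theorem 1.2 applies.

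Use i.i.d. uniform weights in $[0,1]$, and let $\omega_p$ consist of the cells of weight at most $p$. For a cell $\sigma$, put
$$\phi_{\rm f}(p):=\mathbf P[\partial\sigma\in\mathcal F(\omega_p\setminus\sigma)],\qquad\phi_{\rm w}(p):=\mathbf P[\partial\sigma\in\mathcal W(\omega_p\setminus\sigma)].$$
The probability that $\sigma$ lies in the free acycle but not the wired one is $\int_0^1(\phi_{\rm w}-\phi_{\rm f})\,dp$. This is positive for some $\sigma$. Both functions are monotone, so $\phi_{\rm w}>\phi_{\rm f}$ at a common point of continuity. Hence there is an open interval $I\subset(0,1)$ with
$$\inf_I\phi_{\rm w}>\sup_I\phi_{\rm f}. \tag{3.2}$$

Let $p<p'$ lie in $I$, and suppose that $N(\omega_p)<\infty$ with positive probability, hence a.s. Let $\Xi$ be the set of closed cells $\tau$ with $\partial\tau\in\mathcal W(\omega_p)$. For a finite set $Q$, consider the span in $\mathcal W/\mathcal F$ of the boundaries of the cells in $\Xi\setminus Q$. As $Q$ grows, these spans stabilize at a subspace $E$. The cells of $\Xi$ whose boundaries lie outside $E$ form a finite invariant random set, which must be empty.

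So for each $\tau\in\Xi$ there are infinitely many disjoint subsets of $\Xi\setminus\tau$, each of size at most $N(\omega_p)$, whose boundaries span $\partial\tau$ modulo $\mathcal F(\omega_p)$. Almost surely one of them is contained in $\omega_{p'}$. Conditioning on $\sigma\notin\omega_p$, we get $\phi_{\rm w}(p)\le\phi_{\rm f}(p')$. This contradicts (3.2).

For the dual process, use (∗), its analogue for $\partial^*$, and $H_c^k=H_k=0$. These show that the dual free and wired probabilities are $1-\phi_{\rm w}$ and $1-\phi_{\rm f}$, respectively. The same argument, with $p'<p$, gives $N^\dagger(\omega_p)=\infty$. ∎

**Remark 3.4.** For small $p$ the open cells form finite clusters. An open chain with finite boundary can then be restricted to finitely many clusters, so $N=0$.

For $p$ near $1$, suppose that $\partial c=\partial c'$ with $c$ finite and $c'$ open. Then $c-c'=\partial b$ for a possibly infinite chain $b$. Join two $(k+1)$-cells when they share a closed face; the resulting clusters are finite. Let $b'$ be the restriction of $b$ to the clusters that have a closed face in the support of $c$. Then $c-\partial b'$ is finite and open, so again $N=0$. The same arguments apply to $N^\dagger$.

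## 4. Sparse Factors

Frączyk [Fra25] proved, by an entropy argument, that sparse factor of i.i.d. subsets of exact groups are approximately hyperfinite. We need a weighted version. We give a short proof that uses the Föllmer drift [Föl85].

Given $L$ and a function $x\mapsto\hat x$ on $\Gamma$, call $x$ **settled** if this function is constant on $B(x,L)$. Put
$$\Sigma_i\psi(u):=\sum\{\psi(x):d(u,x)=i,\ (x|\hat u)_u\le5\delta\}.$$

**Lemma 4.1.** *For all $L$ and $\eta>0$ there are $R$ and $\epsilon_0>0$ with the following property. If $f\ge0$ is an integrable factor with $\mathbf P[f(x)>0]\le\epsilon_0$, then there is a factor $x\mapsto\hat x$ with $d(x,\hat x)\le R$ such that*
$$\mathbf E[f(x);\ x\text{ is not settled}]\le\eta\,\mathbf Ef.$$
*Moreover, for $i\le L$ and every factor $0\le\psi\le f$,*
$$\mathbf E\,\Sigma_i\psi\le C\,\mathbf E\psi+\eta|B_L|\,\mathbf Ef. \tag{4.1}$$

*Proof.* Assume $\mathbf Ef>0$. Fix $\lambda$ with $\sum_y\lambda^{-d(x,y)}<\infty$, and set $F(x):=\sum_y\lambda^{-d(x,y)}f(y)$. Then $f\le F$, $\mathbf EF\le C\,\mathbf Ef$, and $F>0$ a.s.

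We may take the labels to be Brownian motions $w_\gamma(t)$, $t\in[0,1]$, $\gamma\in\Gamma$. Let $F_t(x)$ be the conditional expectation of $F(x)$ given the paths up to time $t$. By martingale representation,
$$F_t(x)=(\mathbf EF)\exp\Big(\int_0^tb_x\cdot dw-\tfrac12\int_0^t|b_x|^2\,ds\Big)$$
for equivariant predictable processes $b_x$ with values in $\ell^2(\Gamma)$. Write $\|b\|^2:=\int_0^1|b|^2\,ds$.

Fix $x$ and $y\in B(x,L)$, and let $\mathbf Q$ have density $F(x)/\mathbf EF$. By Girsanov's theorem, $\tilde w=w-\int b_x\,ds$ is a Brownian motion under $\mathbf Q$. We have
$$\log\frac{F_t(x)}{F_t(y)}=\int_0^t(b_x-b_y)\cdot d\tilde w+\tfrac12\int_0^t|b_x-b_y|^2\,ds.$$
The left side is at most $L\log\lambda$ in absolute value. Hence $\mathbf E_{\mathbf Q}\|b_x-b_y\|^2\le2L\log\lambda$.

Let $H>1$ and $\mathcal G:=\{F(x)\ge H\,\mathbf EF\}$. On $\mathcal G\cap\{\|b_x\|^2\le\log H\}$ we have $\int_0^1b_x\cdot d\tilde w\ge\frac12\log H$. Stopping and Chebyshev's inequality show that this event has $\mathbf Q$-probability at most $4/\log H$.

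Define a probability measure on $\Gamma$ by $m_x(\gamma):=\|b_x\|^{-2}\int_0^1b_x(s,\gamma)^2\,ds$, or as the point mass at $x$ if $b_x=0$. Since $\|m_x-m_y\|_1\le4\|b_x-b_y\|/\|b_x\|$, we obtain
$$\mathbf E_{\mathbf Q}\big[\|m_x-m_y\|_1;\mathcal G\big]\le\frac8{\log H}+4\sqrt{\frac{2L\log\lambda}{\log H}}=:\zeta(H).$$

Hyperbolic groups have property A [Yu00]. That is, for every $\eta'>0$ there are $R$ and probability measures $\mu_x$ on $B(x,R)$ with $\|\mu_x-\mu_y\|_1\le\eta'$ whenever $d(x,y)\le L$. Put
$$m'_x:=\sum_\gamma m_x(\gamma)\,\gamma_*\mu_{\gamma^{-1}x}.$$
These measures are equivariant, $m_x'$ is supported in $B(x,R)$, and $\|m'_x-m'_y\|_1\le\|m_x-m_y\|_1+\eta'$.

Take new i.i.d. exponential labels $E_\gamma$, and let $\hat x$ minimize $E_\gamma/m'_x(\gamma)$. In this standard coupling, the conditional probability that $\hat x\ne\hat y$ is at most $\|m'_x-m'_y\|_1$. Splitting according to $\mathcal G$ gives
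$$\mathbf E[f(x);\ x\text{ is not settled}]\le\Big(H\epsilon_0+|B_L|\big(\zeta(H)+\eta'\big)\Big)\mathbf EF.$$
Choose $\eta'$ small and $H$ large, and then $\epsilon_0$ small.

For (4.1), apply mass transport and count the vertices $u$ to which a given $x$ contributes. If $x$ is settled, each such $u$ has $\hat u=\hat x$. It therefore lies within $7\delta+1$ of a fixed geodesic $[x,\hat x]$, and at distance $i$ from $x$. There are at most $C$ such vertices. An unsettled $x$ contributes to at most $|B_L|$ vertices. ∎

## 5. Cuts

Fix a marked family $A$ and an integer $\Delta\ge1$. Given $o\in\Gamma$ and $D\in\mathbb Z$, say that $a\in A$ **protrudes** if $D<|a|_o\le D+\Delta$. Only finitely many members protrude. For these, set
$$e_a:=\tfrac12\big(d(o,c_a)+D-r_a\big)=d(o,c_a)-\tfrac12\big(|a|_o-D\big).$$
Seen from $o$, the part of $a$ outside $\mathcal B(o,D)$ has visual size about $q(e_a)$. Two protruding members are **linked** if $(c_a|c_b)_o\ge\min\{e_a,e_b\}-\delta$. This defines a graph.

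A **cut** for a subfamily $A'$ at $(o,D)$ is a set of protruding members of $A'$ with two properties:

- it contains all those with $e_a<\theta$;
- for each component of the graph on the remaining protruding members of $A'$, there is a $u\in\Gamma$ with $d(o,u)=\theta$ and $(c_a|u)_o\ge\theta-\delta$ for all $a$ in the component.

Cuts allow a vector to be split into smaller ones.

**Lemma 5.1.** *Let $Z$ be a marked family, and let $\pi:\mathbb F[A]\to\mathbb F[Z]$ satisfy $|\pi a|_x\le|a|_x$ for all $a$ and $x$. Suppose that $y\in\mathbb F[A']$ has $|y|_o\le D+\Delta$ and vanishes on a cut at $(o,D)$. Then $y$ is a sum $y_0+\dots+y_m$ of vectors with disjoint supports such that:*

*(a) $|y_0|_o\le D$, and each $z\in Z$ with $|z|_o>D$ occurs in at most one $\pi y_i$.*

*(b) For $i\ge1$ there is a $u_i$ with $d(o,u_i)=\theta$ such that*
$$|y_i|_{u_i}<|y_i|_o,\qquad|\pi y_i|_{u_i}<\max\{D,|\pi y_i|_o\}.$$

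*Proof.* Let $y_0$ be the non-protruding part of $y$, and let $y_1,\dots,y_m$ be its nonzero restrictions to the components. If $a$ protrudes and $z$ occurs in $\pi a$, then $|z|_{c_a}\le r_a$. So
$$2(c_z|c_a)_o=|z|_o-|z|_{c_a}+d(o,c_a)\ge|z|_o-D+2e_a. \tag{5.1}$$
By (2.1), two members whose images share a $z$ with $|z|_o>D$ are linked. This proves (a).

Let $u=u_i$ be the vertex given by the definition of a cut. For $a$ in the component,
$$|a|_u=|a|_o+\theta-2(c_a|u)_o\le|a|_o-\theta+2\delta.$$
For $z$ occurring in $\pi a$, we use (5.1), (2.1) and $e_a\ge\theta$ to get
$$|z|_u=|z|_o+\theta-2(c_z|u)_o\le\max\{D-\theta+2\delta,\ |z|_o-\theta+4\delta\}.$$
Since $\theta>4\delta$, (b) follows. ∎

The next lemma shows that sparse families have small cuts. It is essential that $C$ does not depend on $\Delta$.

**Lemma 5.2.** *For all $\Delta$ and $\eta>0$ there is an $\epsilon_1>0$ with the following property. Suppose that $\|A\|\le\epsilon_1$. For each $D\in\mathbb Z$, let $A_D$ be a subfamily with radii at most $D+\beta+1$. Let $\kappa(o,D)$ be the least size of a cut for $A_D$ at $(o,D)$. Then*
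$$\sum_D\mathbf E\,\kappa(o,D)\le C\,\mathbf E\psi+\eta\|A\|,\qquad\text{where }\ \psi(x):=\sum_D\ \sum_{a\in A_D,\ c_a=x}q\Big(\frac{D-r_a}2\Big).$$

*Proof.* Given $o$, $D$ and $u\in\Gamma$, write $h=d(o,u)$, $r=D-h$ and $e'_a=e_a-h$. A **$u$-crossing** is a path $a_0,\dots,a_m$ in the graph of links with all $e'_{a_i}\ge0$, such that $(c_{a_0}|o)_u=0$ and $m$ is the first index with $(c_{a_m}|o)_u>\delta$.

We use the relations $(x|o)_u=h-(x|u)_o$ and $(x|x')_u\ge(x|x')_o-h$. With (2.1), they show that every member $a$ of a $u$-crossing satisfies
$$(c_a|o)_u\le2\delta,\qquad e'_a<d(u,c_a)\le e'_a+\tfrac\Delta2+4\delta,\qquad-e'_a<r_a-r\le\tfrac\Delta2. \tag{5.2}$$
Also, consecutive members satisfy $(c_a|c_b)_u\ge\min\{e'_a,e'_b\}-\delta$.

Let $\nu(u,r)$ be the largest number of disjoint $u$-crossings in $A$, maximized over all $(o,D)$ with $D-d(o,u)=r$. The radii are bounded below. So (5.2) shows that $\nu(u,r)$ is integrable, and that it vanishes when $r$ is below some constant.

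*Step 1: a crossing contains many smaller crossings.* Let $\ell>5\delta$ be an integer, and let $\hat u\in\Gamma$ be arbitrary. Call $a$ **large** if $e'_a\le5\delta$, **small** if $e'_a\ge\ell$, and **medium** otherwise. We claim that, if $\ell$ exceeds a suitable constant, the size of any collection of disjoint $u$-crossings is at most
$$\#\{\text{large }a\}+C\sum_{\substack{a\text{ medium}\\(c_a|\hat u)_u\le5\delta}}q(e'_a)+Cq(\ell)\sum_{i=\ell}^{\ell+6\delta}\Sigma_i\nu(\cdot,r-\ell)(u). \tag{5.3}$$
Here only members of these crossings are counted.

Consider a crossing with no large member. By (2.1), the sites of its two ends have Gromov product at most $\delta$ at $u$. So one of them, $x$, has $(x|\hat u)_u\le2\delta$. Follow the path from that end until the first site $x'$ with $(x|x')_u\le3\delta$. This takes at least one step, since $d(u,x)>5\delta$.

By (2.1), all earlier sites $c$ satisfy $(c|\hat u)_u\le3\delta$. The site $x'$ has product greater than $4\delta$ with its predecessor, so $(x'|\hat u)_u\le4\delta$.

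Divide this subpath into consecutive blocks. A medium member is a block by itself. If a block starts at a small member $a$, choose $u'$ on a geodesic $[o,c_a]$ at distance $h+\ell$ from $o$. Continue the block until it becomes a $u'$-crossing, the next member is medium, or the subpath ends. All sites $c$ in such a block have $(c|u')_o\ge h+\ell-2\delta$. Hence its first and last sites have product at least $\ell-3\delta$ at $u$.

Let $m'$ be the number of blocks that are crossings. Every other block of small members is either followed by a medium member or is the last block. Apply (2.2) at $u$ to the first and last sites of the blocks. This gives
$$q(3\delta)\le C\sum_{a\text{ medium}}q(e'_a)+Cq(\ell)(m'+1).$$
For large $\ell$, the final $1$ is absorbed into the left side.

Each $u'$ above has $(u'|u)_o\ge h-3\delta$, so $\ell\le d(u,u')\le\ell+6\delta$. Also $(u'|c_a)_u\ge\ell>5\delta$ and $(c_a|\hat u)_u\le4\delta$, so $(u'|\hat u)_u\le5\delta$. Over all the given crossings, at most $\nu(u',r-\ell)$ blocks are $u'$-crossings. Summing proves (5.3).

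*Step 2: crossings are sparse.* Let $f_r:=\sum_{r'\le r}\nu(\cdot,r')$. Fix $\ell$, depending only on the Cayley graph, so that the product of $(6\delta+1)q(\ell)$ and the constants in (5.3) and (4.1) is at most $1/4$.

By (5.2), the first two terms of (5.3) involve only members whose marks lie in a bounded neighborhood of $(u,r)$, uniformly in $o$. Maximize over $o$ and sum over radii up to $r$. Then apply Lemma 4.1 to $f_{r-\ell}$, with $L=\ell+6\delta$ and a sufficiently small error. We get
$$\mathbf Ef_r\le C_\Delta\|A\|+\tfrac12\mathbf Ef_{r-\ell},$$
provided that $\mathbf P[f_{r-\ell}>0]\le\epsilon_0$. Here $C_\Delta$ depends only on $\Delta$ and the graph.

The $f_r$ are integer valued and vanish for very negative $r$. If $2C_\Delta\|A\|\le\epsilon_0$, induction on $r$ therefore verifies the proviso and yields
$$\mathbf Ef_\infty\le2C_\Delta\|A\|. \tag{5.4}$$

*Step 3: constructing a cut.* Take all protruding members of $A_D$ with $e_a<\theta$. For each $u$ with $d(o,u)=\theta$, add a smallest set meeting every $u$-crossing in $A_D$. The result is a cut. Indeed, for any remaining component, take $u$ on a geodesic from $o$ to the site of one of its members.

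By Menger's theorem, each added set has size at most (5.3). We now use a new, large value of $\ell$, and take $L=\ell+\Delta+6\delta$.

A member with $e_a\le\theta+5\delta$ has $d(o,c_a)\le C$, because $r_a\le D+\beta+1$. It also has $q((D-r_a)/2)\ge1/C$. Summed over $D$, the expected number of such members is at most $C\,\mathbf E\psi$.

A medium member has $d(u,c_a)\le L$ and
$$q(e'_a)\le C\,q\big(d(u,c_a)/2\big)\,q\big((D-r_a)/2\big).$$
So the second terms of (5.3), summed over $D$, total at most $C\sum_{i\le L}q(i/2)\,\Sigma_i\psi(u)$.

Apply Lemma 4.1 to $f=\psi+f_\infty$ with error $\eta'$. This is possible for small $\epsilon_1$, by (5.4). Since $\mathbf E\psi\le C\|A\|$, we obtain
$$\sum_D\mathbf E\,\kappa(o,D)\le C\,\mathbf E\psi+Cq(\ell)C_\Delta\|A\|+C\eta'|B_L|(1+C_\Delta)\|A\|.$$
Choose $\ell$ large and then $\eta'$ small. ∎

## 6. Relations in Sparse Families

Let $U:\mathbb F[S]\to\mathbb F[Z]$ be a map, and consider its graph
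$$M:=\{(Ux,x):x\in\mathbb F[S]\}\subset\mathbb F[Z\sqcup S].$$
For an integer $t\ge0$, give the members of $Z$ radius $0$, and give $s\in S$ radius $\max\{0,|Us|_{c_s}\}-t$. Denote the resulting heights by $|\cdot|^t_o$. Then
$$|v|^{t+1}_o\le|v|^t_o\le|v|^{t+1}_o+1.$$
At $t=0$ the $S$-coordinates determine the heights on $M$. As $t$ grows, the $Z$-coordinates take over.

A marked family $A$ with nonzero vectors $\xi_a\in M$ is **$t$-adapted** if:

- $c_a$ is a center and $r_a$ is the radius of $\xi_a$ for the heights $|\cdot|^t$;
- for every $v\in M$ and every $o$, $v$ is a combination of vectors $\xi_a$ with $|\xi_a|^t_o\le|v|^t_o$.

By Lemma 2.2(a), such a family satisfies
$$|\xi_a|^t_o\le|a|_o\le|\xi_a|^t_o+\beta. \tag{6.1}$$
The vectors $(Us,s)$ form a $0$-adapted family of density $\|S\|$.

**Proposition 6.1.** *There are $C_0\ge1$ and $\epsilon_2>0$, depending only on the Cayley graph, such that the following holds. If $A$ is $t$-adapted and $\|A\|\le\epsilon_2$, then there is a $(t+1)$-adapted family of density at most $C_0\|S\|+\frac12\|A\|$.*

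*Proof.* Let $\pi:\mathbb F[A]\to M$ send $a$ to $\xi_a$. A **relation** is an element of $\ker\pi$. We first discard locally redundant members of $A$, and show that those remaining have density about $\|S\|$ at most. We then use them to build the new family.

Fix a small $\eta>0$, an integer $T\ge1/\eta$, and $L:=T+\beta+\theta$. Apply Lemma 4.1 to the number of members at a site, with error $\eta/|B_L|$. The fibers of $x\mapsto\hat x$ will be called **classes**. They have diameter at most $2R$.

Let $K^+$ be the $L$-neighborhood of a class $K$. A settled site lies in only one $K^+$. So the pairs $(a,K)$ with $c_a\in K^+$ have density at most $(1+\eta)\|A\|$.

Set $\Delta:=L+2R+\beta$. We take $\epsilon_2$ small enough for this use of Lemma 4.1, and for Lemma 5.2 with $\Delta$ and $\eta$.

By averaging over the residue classes modulo $T$, we can choose one, $\mathcal D$, such that
$$\mathbf E\sum_{a:\,c_a=x}\ \sum_{D\in\mathcal D,\ D\ge r_a}q\Big(\frac{D-r_a}2\Big)\le C\eta\|A\|. \tag{6.2}$$

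*Step 1: long relations among small members.* For $D\in\mathcal D$, call a relation **$D$-low** if all its members have radius at most $D$. Let $\mathcal R_D$ be the span of the $D$-low relations $y$ with $\operatorname{rad}y\le D+\beta+\theta$. These spaces vanish for $D<-t$, and their union is $\ker\pi$.

Choose a smallest cut at $(o,D)$ for $\{a:r_a\le D\}$. As $H\le D+\Delta$ increases, the $D$-low relations with $|y|_o\le H$ form an increasing sequence of spaces. Restrict them to the cut, choose a basis compatible with the resulting flag, and lift it.

This gives a set $\mathcal E(o,D)$ of relations, no larger than the cut, with the following property. Any $D$-low relation with $|y|_o\le D+\Delta$ can be made to vanish on the cut by subtracting a combination of elements of $\mathcal E(o,D)$ of height at most $|y|_o$. By Lemma 5.2 and (6.2), the sets $\mathcal E(o,D)$ together have density at most $C\eta\|A\|$.

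We claim:

(∗∗) *Every $D$-low relation $y$ with $\operatorname{rad}y\le D+\Delta$ lies in the span of $\mathcal R_D$ and the sets $\mathcal E(o,D)$, $o\in\Gamma$.*

We use induction on $\rho=\operatorname{rad}y$, and may assume that $\rho>D+\beta+\theta$. Let $o$ be a center. Subtract elements of $\mathcal E(o,D)$ so that $y$ vanishes on the cut, and write $y=\sum y_i$ as in Lemma 5.1.

Since $\pi y=0$, part (a) of that lemma gives $|\pi y_i|_o^t\le D$ for all $i$. As $A$ is adapted, $\pi y_i=\pi y'_i$, where $y_i'$ uses only members of radius at most $D$ and $|y'_i|_o\le D+\beta$. For $i\ge1$, the $D$-low relation $y_i-y'_i$ has height less than $\rho$ from $u_i$. The remainder $y_0+\sum_{i\ge1}y'_i$ lies in $\mathcal R_D$. This proves (∗∗).

*Step 2: discarding members.* For a class $K$ and $D\in\mathcal D$, put
$$A_{K,D}:=\{a:c_a\in K^+,\ D<r_a\le D+T\}.$$
Let $\mathcal R_{K,D}$ be the span of the $(D+T)$-low relations with $|y|_o\le D+L$ for some $o\in K$. Then $\mathcal R_{D+T}=\sum_K\mathcal R_{K,D}$. Every $y\in\mathcal R_{K,D}$ satisfies
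$$|y|_o\le D+L+2R\quad\text{for all }o\in K, \tag{6.3}$$
and its members of radius greater than $D$ belong to $A_{K,D}$.

Order $A_{K,D}$ by radius, breaking ties arbitrarily. Put the projection of $\mathcal R_{K,D}$ to $\mathbb F[A_{K,D}]$ in reduced echelon form, with the largest members as pivots. For each pivot $a$ we obtain a **pivot relation** in $\mathcal R_{K,D}$. It expresses $a$ through non-pivots of radius at most $r_a$ and members of radius at most $D$.

Let $A'\subset A$ be the union of the sets of non-pivots over all $K$ and $D$. The pivot relations have density at most $(1+\eta)\|A\|-\|A'\|$.

Modulo pivot relations, each element of $\mathcal R_{K,D}$ is $D$-low, and by (6.3) it is covered by (∗∗). Induction on $D$ shows that $\ker\pi$ is spanned by the pivot relations and the sets $\mathcal E(o,D)$.

Since $M\cong\mathbb F[S]$, the map $\pi$ has a section $\iota$. Writing $\mathrm{id}=\iota\pi+(\mathrm{id}-\iota\pi)$, we see that the identity of $\mathbb F[A]$ factors through the union of $S$ and this spanning family of relations. Lemma 2.1 gives
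$$\|A\|\le\|S\|+(1+\eta)\|A\|-\|A'\|+C\eta\|A\|.$$
That is,
$$\|A'\|\le\|S\|+C\eta\|A\|. \tag{6.4}$$

*Step 3: the new family.* From now on, heights and radii in $M$ refer to $t+1$ unless indicated otherwise. For a lens $\Lambda$ at $(u,\rho)$, let $M(\Lambda)$ consist of the vectors of $M$ all of whose coordinates have marks in $\Lambda$. Let $M'(\Lambda)$ be the span of those of radius less than $\rho$.

Choose vectors in $M(\Lambda)$ that form a basis modulo $M'(\Lambda)$. Each has radius $\rho$ and center $u$. Doing this for all lenses defines a family.

This family is $(t+1)$-adapted. Indeed, let $v$ have center $u$ and radius $\rho$. By Lemma 2.2(a), $\Lambda=\mathcal B(u,\rho)\cap\mathcal B(o,|v|_o)$ is a lens. So $v$ is a combination of chosen vectors and vectors of smaller radius, all in $M(\Lambda)$. Now use induction on the radius, which is bounded below.

It remains to bound the density. Given $\rho$, put $D=\rho-\beta$, and let $D_0\in\mathcal D$ satisfy $D_0\le\rho<D_0+T$. Define
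$$A_D:=\{a\in A':r_a\le\rho+1\}\cup\{a\in A:r_a\le D_0\}.$$
Let $\Lambda$ be a lens at $(u,\rho)$, and let $v\in M(\Lambda)$. Then $|v|^t_u\le\rho+1$. Hence $v=\pi y$, where the members of $y$ have radius at most $\rho+1$ and
$$|y|_u\le\rho+1+\beta\le D_0+L.$$
Its members of radius greater than $D_0$ lie in $A_{K,D_0}$, where $K$ is the class of $u$. Eliminate the pivots among them. By (6.3), this leaves a $y\in\mathbb F[A_D]$ with $\pi y=v$ and $|y|_u\le D+\Delta$.

Suppose that such a $y$ vanishes on a fixed smallest cut for $A_D$ at $(u,D)$. Lemma 5.1 applies, by (6.1). Every mark outside $\Lambda$ has height greater than $D$ from $u$, so part (a) shows that each $\pi y_i$ lies in $M(\Lambda)$. Each also has radius less than $\rho$: for $i=0$ because $D<\rho$, and for $i\ge1$ by part (b). Thus $v\in M'(\Lambda)$. Consequently,
$$\dim M(\Lambda)/M'(\Lambda)\le\kappa(u,D).$$

Apply Lemma 5.2 to the families $A_D$. Their first parts contribute at most $C\|A'\|$ to $\mathbf E\psi$. For their second parts, sum the geometric series over the values $D\ge D_0-\beta$ that correspond to each $D_0$. By (6.2), these contribute at most $C\eta\|A\|$.

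By Lemma 2.2(b) and (6.4), the new family therefore has density at most $C\|S\|+C\eta\|A\|$. Here $C$ does not depend on $\eta$, so we may choose $\eta$ with $C\eta\le1/2$. ∎

*Proof of Theorem 1.3.* Take $\epsilon_*=\epsilon_2/(2C_0)$ and $C_*=2C_0+1$. We may assume that $\|S\|>0$. By Proposition 6.1 and induction, for every $t$ there is a $t$-adapted family of density at most $2C_0\|S\|$.

(a) Let $V:\mathbb F[Y]\to\ker U$ be a map. For $y\in Y$, the vector $(0,Vy)\in M$ has negative height from $c_y$ once $t$ is large. Choose $t$ so that the members $y$ for which this fails have density at most $\|S\|$.

For every other $y$, the vector $(0,Vy)$ is a combination of adapted vectors of negative height from $c_y$. These have zero $Z$-component, so their $S$-components lie in $\ker U$. Let $S'$ consist of the adapted vectors with zero $Z$-component, together with the vectors $Vy$ for the exceptional $y$. Then $V$ factors through $\mathbb F[S']$ as required.

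(b) Suppose that $v=Ux$ spans a line isolated by the ball $B(o,D)$. For all large $t$ we have $|(v,x)|^t_o\le D$. So $(v,x)$ is a combination of adapted vectors whose $Z$-components are supported in that ball. One of these components is nonzero, and hence spans the line.

For each $t$, mass transport shows that the lines spanned by $Z$-components of adapted vectors have density at most $2C_0\|S\|$. Fatou's lemma completes the proof. ∎

## 7. Open Problems

**Question 7.1.** Theorem 1.1 produces an interval of nonuniqueness. For $2\le k\le n-2$, is the whole set of $p$ with $N(\omega_p)>0$ an interval? What happens at its endpoints?

**Question 7.2.** Does Theorem 1.2 hold for every torsion-free hyperbolic group and every $k\ge1$ below its cohomological dimension over $\mathbb F$, without the assumption on $H_c^j$?

**Question 7.3.** For Poisson–Voronoi percolation in $\mathbb H^n$, is there a nonuniqueness interval for each $1\le k\le n-1$, and are these intervals disjoint? That would give $2n-1$ phases, extending the three phases of [BS01].

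**Question 7.4.** In Theorem 1.3, does the image of $U$ always have a basis that is a factor of i.i.d.?

## References

[ABFG25] M. Abért, N. Bergeron, M. Frączyk and D. Gaboriau. On homology torsion growth. *J. Eur. Math. Soc.* 27 (2025).

[ACCFR83] M. Aizenman, J. T. Chayes, L. Chayes, J. Fröhlich and L. Russo. On a sharp transition from area law to perimeter law in a system of random surfaces. *Comm. Math. Phys.* 92 (1983).

[AD23] G. Avramidi and T. Delzant. Group rings and hyperbolic geometry. arXiv:2309.16791.

[BH99] M. Bridson and A. Haefliger. *Metric Spaces of Non-Positive Curvature.* Springer, 1999.

[BS96] I. Benjamini and O. Schramm. Percolation beyond $\mathbb Z^d$, many questions and a few answers. *Electron. Comm. Probab.* 1 (1996).

[BS01] I. Benjamini and O. Schramm. Percolation in the hyperbolic plane. *J. Amer. Math. Soc.* 14 (2001).

[Can84] J. W. Cannon. The combinatorial structure of cocompact discrete hyperbolic groups. *Geom. Dedicata* 16 (1984).

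[Coh64] P. M. Cohn. Free ideal rings. *J. Algebra* 1 (1964).

[DKS20] P. Duncan, M. Kahle and B. Schweinhart. Homological percolation on a torus: plaquettes and permutohedra. arXiv:2011.11903.

[Dod79] J. Dodziuk. $L^2$ harmonic forms on rotationally symmetric Riemannian manifolds. *Proc. Amer. Math. Soc.* 77 (1979).

[DS24] P. Duncan and B. Schweinhart. Some properties of the plaquette random-cluster model. arXiv:2406.08043.

[Föl85] H. Föllmer. An entropy approach to the time reversal of diffusion processes. In *Stochastic Differential Systems*, Springer, 1985.

[Fra25] M. Frączyk. Infinitesimal containment and sparse factors of iid. arXiv:2512.09301.

[Gab05] D. Gaboriau. Invariant percolation and harmonic Dirichlet functions. *Geom. Funct. Anal.* 15 (2005).

[Hut19] T. Hutchcroft. Percolation on hyperbolic graphs. *Geom. Funct. Anal.* 29 (2019).

[KBS26] S. Kanazawa, O. Bobrowski and P. Skraba. Sharp phase transition for the formation of infinite tubes. arXiv:2605.14910.

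[LP16] R. Lyons and Y. Peres. *Probability on Trees and Networks.* Cambridge University Press, 2016.

[LPS06] R. Lyons, Y. Peres and O. Schramm. Minimal spanning forests. *Ann. Probab.* 34 (2006).

[OAI26] OpenAI. Nonuniqueness of percolation on nonamenable quasi-transitive graphs. Preprint, github.com/openai/math, 2026.

[STY17] P. Skraba, G. Thoppe and D. Yogeshwaran. Randomly weighted $d$-complexes: minimal spanning acycles and persistence diagrams. arXiv:1701.00239.

[Yu00] G. Yu. The coarse Baum–Connes conjecture for spaces which admit a uniform embedding into Hilbert space. *Invent. Math.* 139 (2000).
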